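\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\pt}{\mathsf p}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Res}{\operatorname*{Res}}

\begin{document}
\begin{center}
{\LARGE\bf The descendant potential of K3 surfaces\\[4pt] via Symplectic Field Theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

\begin{abstract}
We give a closed formula for the reduced Gromov--Witten invariants of a K3 surface in every primitive class, in all genera and with arbitrary descendant insertions. Its stationary part proves a conjecture of Oberdieck. Descendants of the unit enter through two hodograph equations. The formula is built from the spectral data of the cnoidal wave of the KdV hierarchy.
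\end{abstract}

\section*{Introduction}

Symplectic Field Theory \cite{EGH} computes Gromov--Witten invariants by cutting the target along a hypersurface. Each piece contributes a wave function, the cylinder over the cut contributes commuting Hamiltonians, and descendants are inserted by solving Schr\"odinger equations. For target curves this leads to an explicit theory in all genera. The Hamiltonians are those of the quantized dispersionless KdV hierarchy \cite{R}, and descendants of the unit are removed by Virasoro constraints \cite{OP}.

The K3 surface is the two-dimensional counterpart of the elliptic curve, and no comparable answer has been available for it. Its ordinary invariants in nonzero classes vanish, and curves are counted by the reduced theory instead. The Virasoro constraints recently established for complete intersections \cite{OAI} concern the ordinary theory only. In primitive classes, Bryan and Leung \cite{BL} evaluated the reduced invariants with point insertions. Maulik, Pandharipande and Thomas \cite{MPT} gave an algorithm for all descendant invariants and proved that their generating series are quasimodular. Oberdieck and Pixton \cite{ObPi} proved a holomorphic anomaly equation for these series. Oberdieck \cite{Ob} then conjectured a closed formula for the stationary sector, where the unit has no descendants, and found a recursion that removes such descendants in many cases. To our knowledge his conjecture has remained open, and no formula has been proposed for the full theory.

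\vspace{0.5cm}

In this paper we prove Oberdieck's conjecture (Theorem \ref{stationary}) and extend it to the full descendant potential of every primitive class (Theorem \ref{main}). Divisible classes are not treated. They reduce to primitive ones under the multiple cover formula conjectured in \cite{ObPa}.

We cut an elliptic K3 surface along the boundary of a neighbourhood of a fibre $E$. The Hamiltonians of $E\times S^1$ are studied in \cite{RSS}, but we need only one of their matrix elements. The resulting Schr\"odinger equations hold for every elliptic fibration at once, and this forces the potential to be Gaussian in the insertions from $H^2$. The Hamiltonians are also derivatives of a single function. The equality of its mixed derivatives, together with the anomaly equation, determines the Gaussian completely. We work throughout with algebraic relative invariants, so no analytic foundations are required.

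Two ingredients come from earlier work. The factorization of fibre and point insertions by degeneration goes back to \cite{MPT}, and the use of the anomaly equation to reach descendants of the unit is due to Oberdieck \cite{Ob}. The final formula has the shape of the $u$-plane integrals of Donaldson theory \cite{MW}.

\section{Gromov--Witten preliminaries}

We fix notation and state the three known results on which the computation rests. Any term with a negative index is zero unless it is explicitly defined.

Let $S$ be a complex projective K3 surface, $\pt$ the class of a point and $\beta$ a primitive effective class. We collect the insertions in
$$\mathbf t(\psi)=\sum_{k\ge0}(s_k+\gamma_k+p_k\pt)\,\psi^k,\qquad \gamma_k\in H^2(S,\C),$$
and define the descendant potential of $\beta$ by
$$Z_\beta=\sum_{g,n\ge0}\frac1{n!}\int_{[\overline M_{g,n}(S,\beta)]^{\mathrm{red}}}\ \prod_{i=1}^n\ev_i^*\mathbf t(\psi_i).$$
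The reduced class has dimension $g+n$. This fixes the genus of each monomial, so no genus parameter is needed.

Write $\partial_k=\partial/\partial s_k$, and let $\Phi_0(s)$, $\Phi_1(s)$ be the descendant potentials of a point in genus $0$ and $1$. The ordinary potential of $S$ comes from constant maps and equals
$$\Phi=\sum_kp_k\,\partial_k\Phi_0+\frac12\sum_{k,l}(\gamma_k\cdot\gamma_l)\,\partial_k\partial_l\Phi_0+24\,\Phi_1 .$$
It vanishes at $s=0$. Formulas are simplest for the product $\cZ_\beta=\mathrm e^{\Phi}Z_\beta$.

The first result is the standard consequence of deformation invariance and of the density of the monodromy group in the stabilizer of $\beta$.

\begin{thm}[see \cite{MPT,Ob}]\label{gram}
The potential $Z_\beta$ is a power series in $s_k$, $p_k$ and the intersection numbers $\gamma_k\cdot\beta$, $\gamma_k\cdot\gamma_l$. This series depends on $(S,\beta)$ only through $\beta^2$.
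\end{thm}

We may therefore take $S$ elliptic, with section $\sigma$ and fibre class $F$, and $\beta=W+mF$ with $W=\sigma+F$ and $m\ge-1$. Here $W^2=F^2=0$, $W\cdot F=1$ and $\beta^2=2m$. Write
$$\gamma_k=f_kF+w_kW+\alpha_k,\qquad \alpha_k\in\{F,W\}^\perp,$$
and let $\alpha_k^1,\dots,\alpha_k^{20}$ be orthonormal coordinates of $\alpha_k$. We set
$$\sZ=\sum_{m\ge-1}q^mZ_{W+mF},\qquad \cZ=\mathrm e^{\Phi}\,\sZ .$$

\begin{thm}[\cite{MPT,MP}]\label{gluing}
Let $E\subset S$ be a smooth fibre.
\begin{itemize}
\item[a)] The degeneration formula \cite{Li} for $S\rightsquigarrow S\cup_E(\PP^1\times E)$ holds in the classes $W+mF$, with the reduced class on $(S,E)$ and the ordinary virtual class on $(\PP^1\times E,E)$.
\item[b)] Consider maps to $\PP^1\times E$ relative to the fibres over $0$ and $\infty$, with an interior marking $i$. The push-forward of $\ev_i^*[E]\cap[\overline M]^{\mathrm{vir}}$ to the corresponding space of maps to the rubber is the virtual class of that space.
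\end{itemize}
\end{thm}

For even $k\geq2$ let $G_k=\frac12\zeta(1-k)+\sum_{n\ge1}\sum_{d|n}d^{k-1}q^n$, and let $\Delta=q\prod_{n\ge1}(1-q^n)^{24}$. The ring $\C[G_2,G_4,G_6,\Delta^{-1}]$ carries the derivations $D=q\,\mathrm d/\mathrm dq$, $\sT=\partial/\partial G_2$ and $\wt$, which multiplies a form by its weight. They satisfy
$$[\sT,D]=-2\wt,\qquad DG_2=-2G_2^2+\tfrac56G_4 .$$
We apply them to power series coefficient by coefficient. Define
$$\sH=2\partial_0\partial_{f_0}-2\sum_k\big(p_k\partial_{f_{k+1}}+w_k\partial_{k+1}\big)-\sum_{i=1}^{20}R_i^2,\qquad R_i=\sum_k\big(\alpha_k^i\,\partial_{f_k}-w_k\,\partial_{\alpha_k^i}\big).$$

\begin{thm}[\cite{BL,MPT,BOPY,ObPi}]\label{anomaly}
The constant term of $\sZ$ is $1/\Delta$, and every coefficient of $\sZ$ is a homogeneous element of $\Delta^{-1}\C[G_2,G_4,G_6]$. Its weight is $-12$ plus $2k-2$, $2k$, $2k+1$, $2k+2$, $2k+4$ for each factor $s_k$, $f_k$, $\alpha_k^i$, $w_k$, $p_k$ respectively. Moreover
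$$\sT\sZ=\sH\sZ+2\big(\partial_0\Phi\,\partial_{f_0}+\partial_{f_0}\Phi\,\partial_0\big)\sZ .$$
\end{thm}

This is the anomaly equation of \cite{ObPi} in the descendant form used in \cite{Ob}. Expanding $\sum R_i^2$ gives the terms written there with the coefficient $20$ and the map $\sigma$.

Each $R_i$ is an infinitesimal isometry, so $R_i\Phi=0$. Writing derivatives of $\Phi_0$ as subscripts, the topological recursion relations of a point give
$$\Phi_{0;k+1,l}+\Phi_{0;k,l+1}=\Phi_{0;0,k}\Phi_{0;0,l},\qquad \Phi_{0;l+1,k,m}=\Phi_{0;0,l}\Phi_{0;0,k,m},$$
$$24\,\partial_{l+1}\Phi_1=24\,\Phi_{0;0,l}\,\partial_0\Phi_1+\Phi_{0;0,0,l}.$$
These three identities say that $\sH\,\mathrm e^{\Phi}=0$. The anomaly equation thus becomes
\begin{equation}\label{hae}
\sT\cZ=\sH\cZ .
\end{equation}

\section{Tube potential}

In this section we derive Schr\"odinger equations for $\cZ$ and use them to find its dependence on $\gamma$ and $p$.

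Degenerate $S$ as in Theorem \ref{gluing}, and let $\omega$ be the point class of $E$. The pull-back of $\mathbf t$ to the cap $\PP^1\times E$ is $\sum_k(s_k+w_k\omega)\psi^k$. A curve of class $W+mF$ consists of $\sigma$ and fibres. Hence the two halves of a degenerate map are connected and meet in a single node, and this node lies over the fixed point $\sigma\cap E$. Only the term $1\otimes\omega$ of the diagonal of $E$ contributes, and
$$\sZ=\sZ^{\mathrm{rel}}\cdot\mathsf Y .$$
Here $\sZ^{\mathrm{rel}}$ is the potential of $(S,E)$ with relative insertion $1$, and $\mathsf Y(q,s,w)$ is that of the cap with relative insertion $\omega$.

Now add one insertion $\tau_k(F)$ or $\tau_k(\pt)$, and specialize it to the cap. Then split the cap into a tube, which carries this insertion, and a new cap. The horizontal components of a curve of degree one over $\PP^1$ are rational, hence constant in $E$. The two ends of the tube therefore have the same image in $E$, and the second gluing is again through $1\otimes\omega$. So the extra insertion multiplies $\sZ$ by the potential of the tube.

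On the tube the two insertions are $\tau_k([E])$ and $\tau_k([E]\,\omega)$. By Theorem \ref{gluing}b) they give rubber integrals with insertions $\tau_k(1)$ and $\tau_k(\omega)$. Let $\overline M^\sim_{g,n}(d)$ be the space of maps to the rubber of degree $1$ over $\PP^1$ and $d$ over $E$, and let $\ev_0$ be the evaluation at the end over $0$. We define the tube potential by
$$\mathfrak H(q,s,w)=\sum_kw_k\partial_k\Phi_0+\sum_{g,d\ge0}\sum_{n\ge1}\frac{q^d}{n!}\int_{[\overline M^\sim_{g,n}(d)]^{\mathrm{vir}}}\ev_0^*\omega\ \prod_{i=1}^n\sum_k(s_k+w_k\ev_i^*\omega)\psi_i^k .$$
The first term accounts for the factor $\mathrm e^\Phi$. We obtain the Schr\"odinger equations
\begin{equation}\label{schr}
\frac{\partial\cZ}{\partial f_k}=\frac{\partial\mathfrak H}{\partial s_k}\,\cZ,\qquad\qquad \frac{\partial\cZ}{\partial p_k}=\frac{\partial\mathfrak H}{\partial w_k}\,\cZ .
\end{equation}

To solve them, put
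$$\cM=\cZ\big|_{\gamma=p=0},\qquad \cA_k=\frac{\partial\mathfrak H}{\partial s_k}\Big|_{w=0},\qquad \cB_k=\frac{\partial\mathfrak H}{\partial w_k}\Big|_{w=0}.$$
These are series in $q$ and $s$, and $\cM=1/\Delta+O(s)$ is invertible. By Theorem \ref{gram}, the restriction of $\cZ$ to $f=w=p=0$ is a series in the products $\alpha_k\cdot\alpha_l$. Define $\cC_{kl}=\cC_{lk}$ by writing its linear part as $\frac12\cM\sum\cC_{kl}\,\alpha_k\cdot\alpha_l$. With $[q^m]$ denoting the coefficient of $q^m$, set
\begin{equation}\label{gauss}
\cZ'_\beta=[q^{\beta^2/2}]\ \cM\exp\Big(\sum_k\cA_k\,\gamma_k\cdot\beta+\frac12\sum_{k,l}\cC_{kl}\,\gamma_k\cdot\gamma_l+\sum_k\cB_k\,p_k\Big)
\end{equation}
and $\cZ'=\sum_mq^m\cZ'_{W+mF}$. We show in three steps that $\cZ=\cZ'$.

\medskip\noindent\textsc{Step 1.} On $w=0$, equations \eqref{schr} integrate to
$$\cZ=\exp\Big(\sum_k(f_k\cA_k+p_k\cB_k)\Big)\,\cZ\big|_{f=p=0}.$$
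So $\cZ=\cZ'$ on $w=0$, up to terms at least quadratic in the products $\alpha_k\cdot\alpha_l$. Choose isotropic $e,e'\in\{F,W\}^\perp$ with $e\cdot e'=1$. For $\beta=W+mF$, the two sequences
$$\gamma_k=w_kW+f_kF,\qquad \gamma_k'=(mw_k+f_k)F+w_ke+f_ke'$$
have the same intersection numbers with $\beta$ and among themselves. The second has no $W$-component, and its products $w_kf_l+f_kw_l$ are linear in $f$. By Theorem \ref{gram}, $\cZ=\cZ'$ on $\alpha=0$, for all $w$, up to terms at least quadratic in $f$.

\medskip\noindent\textsc{Step 2.} Define $\tilde q$ by $q=\tilde q\exp\big(-\sum_kw_k\cA_k(\tilde q)\big)$. Changing variable in a residue gives, for every Laurent series $h$,
$$\sum_mq^m\,[q^m]\big(h\,\mathrm e^{m\sum_kw_k\cA_k}\big)=\frac{h(\tilde q)}{1-\sum_kw_k(D\cA_k)(\tilde q)} .$$
Since $\gamma_k\cdot(W+mF)=f_k+mw_k$, this formula applies to $\cZ'$ and shows that
$$\frac{\partial\cZ'}{\partial f_k}=\Big(\cA_k(\tilde q)+\sum_l\cC_{kl}(\tilde q)w_l\Big)\cZ',\qquad \frac{\partial\cZ'}{\partial p_k}=\cB_k(\tilde q)\,\cZ' .$$
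Compare this with \eqref{schr} at $\alpha=f=0$, using Step 1. We find
\begin{equation}\label{tube}
\frac{\partial\mathfrak H}{\partial s_k}=\cA_k(\tilde q)+\sum_l\cC_{kl}(\tilde q)w_l,\qquad \frac{\partial\mathfrak H}{\partial w_k}=\cB_k(\tilde q).
\end{equation}
Hence $\cZ'$ satisfies \eqref{schr} for all values of the variables.

\medskip\noindent\textsc{Step 3.} We use induction on the degree in $(\gamma,p)$, for all $m$ at once. In degree zero, $\cZ=\cZ'$ by the definition of $\cM$. Suppose they agree in degrees below $n$. By \eqref{schr}, the degree $n$ part of $\cZ_\beta-\cZ'_\beta$ is killed by every $\partial_{p_k}$, and by the derivative of any $\gamma_k$ in the direction $F$.

This difference is invariant under the complex isometries fixing $\beta$, by Theorem \ref{gram}. By Witt's theorem, $F$ may thus be replaced by any isotropic $F'$ with $F'\cdot\beta=1$. Such vectors span $H^2(S,\C)$, so the degree $n$ part vanishes.

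\medskip
Finally we equate the mixed derivatives of $\mathfrak H$ in \eqref{tube}. At $w=0$ we have $\tilde q=q$ and $\partial\tilde q/\partial w_l=q\cA_l$. We have proved

\begin{thm}\label{structure}
For every primitive $\beta$, the potential $\cZ_\beta$ is given by \eqref{gauss}. Moreover
\begin{equation}\label{mixed}
\partial_k\cB_l=\cC_{kl}+\cA_l\,D\cA_k .
\end{equation}
\end{thm}

\section{Descendants of the unit and transport equations}

We now turn the known equations for $\cZ$ into equations for $\cM$, $\cA_k$, $\cB_k$ and $\cC_{kl}$. The last three have quasimodular coefficients, by Theorem \ref{anomaly}. We only need $\cZ$ to first order in $w$. By Theorem \ref{structure},
$$\cZ^\circ:=\cZ\big|_{w=0}=\cM\exp\Big(\sum_kf_k\cA_k+\sum_kp_k\cB_k+\frac12\sum_{k,l}\cC_{kl}\,\alpha_k\cdot\alpha_l\Big),$$
$$\frac{\partial\cZ}{\partial w_k}\Big|_{w=0}=D(\cA_k\cZ^\circ)+h_k\cZ^\circ,\qquad h_k=\sum_l\cC_{kl}f_l .$$

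Let $L=\partial_0-\sum_ks_{k+1}\partial_k$. The string equation for $\cZ^\circ$ reads
\begin{equation}\label{string}
\begin{gathered}
L\cM=0,\qquad L\cA_k=\cA_{k-1},\qquad L\cB_k=\cB_{k-1}+\delta_{k0}s_0,\\
L\cC_{kl}=\cC_{k-1,l}+\cC_{k,l-1}+\delta_{k0}\delta_{l0}.
\end{gathered}
\end{equation}
The divisor equations for $F$ and for a class in $\{F,W\}^\perp$ read
\begin{equation}\label{divisor}
\cA_0=1+\sum_ks_{k+1}\cA_k,\qquad \cC_{0l}=\sum_ks_{k+1}\cC_{kl}+\cB_{l-1}+\delta_{l0}s_0 .
\end{equation}

For the anomaly equation, expand $\sH=\sH^\circ+\sum_kw_k\sH^k+O(w^2)$, where
\begin{align*}
\sH^\circ&=2\partial_0\partial_{f_0}-2\sum_lp_l\partial_{f_{l+1}}-\sum_{l,m}(\alpha_l\cdot\alpha_m)\partial_{f_l}\partial_{f_m},\\
\sH^k&=-2\partial_{k+1}+20\,\partial_{f_k}+2\sum_{l,i}\alpha_l^i\,\partial_{\alpha_k^i}\partial_{f_l}.
\end{align*}
At order zero in $w$, equation \eqref{hae} is $(\sT-\sH^\circ)\cZ^\circ=0$. Divide by $\cZ^\circ$ and take the coefficients of $f_k$, $p_k$ and $\alpha_k\cdot\alpha_l$. This gives
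\begin{equation}\label{order0}
\begin{gathered}
(\sT-2\cA_0\partial_0)\cA_k=0,\qquad (\sT-2\cA_0\partial_0)\cB_k=-2\cA_{k+1},\\
(\sT-2\cA_0\partial_0)\cC_{kl}=-2\cA_k\cA_l .
\end{gathered}
\end{equation}

At order one in $w$, equation \eqref{hae} is
\begin{equation}\label{order1}
(\sT-\sH^\circ)\big(D(\cA_k\cZ^\circ)+h_k\cZ^\circ\big)=\Big(-2\partial_{k+1}+20\cA_k+2\sum_{l,m}\cA_l\cC_{km}\,\alpha_l\cdot\alpha_m\Big)\cZ^\circ .
\end{equation}
The series $\cA_k\cZ^\circ=\partial_{f_k}\cZ^\circ$ is killed by $\sT-\sH^\circ$, and $\sH^\circ$ commutes with $D$. Hence
$$(\sT-\sH^\circ)D(\cA_k\cZ^\circ)=-2\wt(\cA_k\cZ^\circ).$$
The Leibniz rule and the last equation of \eqref{order0} give
\begin{multline*}
(\sT-\sH^\circ)(h_k\cZ^\circ)=-2\partial_0(\cC_{k0}\cZ^\circ)\\
+2\Big(-\cA_k\sum_lf_l\cA_l+\sum_lp_l\cC_{k,l+1}+\sum_{l,m}\cA_l\cC_{km}\,\alpha_l\cdot\alpha_m\Big)\cZ^\circ .
\end{multline*}
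The explicit terms in $\alpha$ cancel in \eqref{order1}, and we are left with
$$\partial_{k+1}\cZ^\circ=\Big(\wt+10+\sum_lf_l\cA_l\Big)(\cA_k\cZ^\circ)+\partial_0(\cC_{k0}\cZ^\circ)-\sum_lp_l\cC_{k,l+1}\cZ^\circ .$$
Dividing by $\cZ^\circ$ and comparing coefficients once more, we get

\begin{thm}\label{transport}
For $k\ge0$ let $V_k=\partial_{k+1}-\cA_k\wt-\cC_{k0}\partial_0$. Then
$$V_k\cA_l=\cA_k\cA_l,\qquad V_k\cC_{lm}=0,\qquad V_k\cB_l=-\cC_{k,l+1},$$
$$V_k\log\cM=(\wt+10)\cA_k+\partial_0\cC_{k0}.$$
\end{thm}

\section{Elliptic calculus}

Here we introduce the series of \cite{Ob} and derive the identities they satisfy. With sums over even $k$, let
$$\wp(z)=\frac1{z^2}+2\sum_{k\ge4}G_k\frac{z^{k-2}}{(k-2)!},\qquad \xi(z)=\frac1z-2\sum_{k\ge2}G_k\frac{z^{k-1}}{(k-1)!},$$
$$P=\wp+2G_2=-\xi',\qquad X=\wp-4G_2 .$$
Take the branch $X^{1/2}=z^{-1}+O(z)$. For $k\ge-1$ put $\varphi_k=\frac{(-1)^k}{(2k+1)!!}X^{k+1/2}$, where $(-1)!!=1$. Then
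\begin{equation}\label{phi}
\frac{\mathrm d\varphi_{k+1}}{\mathrm dX}=-\frac12\varphi_k,\qquad X\varphi_k=-(2k+3)\varphi_{k+1}.
\end{equation}
Define
\begin{equation}\label{ABC}
\begin{gathered}
A_k=\Res_{z=0}\varphi_k,\qquad B_k=-\Res_{z=0}\varphi_{k+1}P,\\
C_{kl}=-\Res_{z_1=0}\Res_{z_2=0}\varphi_k(z_1)\varphi_l(z_2)P(z_1-z_2),
\end{gathered}
\end{equation}
where the residue in $z_2$ is taken first. These are quasimodular forms of weights $2k$, $2k+4$ and $2k+2l+2$. The same formulas give $A_{-1}=B_{-1}=0$, in agreement with our convention. Since $\varphi_0$ has a simple pole with residue $1$,
\begin{equation}\label{E0}
A_0=1,\qquad C_{k0}=B_{k-1}.
\end{equation}
From $\sT X=-4$ and $\sT P=2$ we get $\sT\varphi_k=2\varphi_{k-1}$, and hence
\begin{equation}\label{E1}
\sT A_k=2A_{k-1},\qquad \sT B_k=2B_{k-1}-2A_{k+1}.
\end{equation}

The function $\xi$ is the logarithmic derivative of the odd theta function. The heat equation therefore gives $D\xi=\frac12\xi''+\xi\xi'$. Differentiating in $z$ and using $\frac12\wp''=3\wp^2-5G_4$, we find
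$$(D-\xi\partial_z)P=3\wp^2-5G_4-P^2=2XP-6DG_2 .$$
As $X=P-6G_2$, it follows that $(D-\xi\partial_z)X=2XP-12DG_2$. By \eqref{phi},
$$D\varphi_{k+1}=\xi\varphi_{k+1}'+(2k+3)\varphi_{k+1}P+6(DG_2)\varphi_k .$$
Integration by parts gives $\Res\xi\varphi_{k+1}'=-B_k$. Taking residues, we obtain
\begin{equation}\label{E2}
DA_{k+1}+(2k+4)B_k=6(DG_2)A_k .
\end{equation}

For the double residues, write $P(z_1-z_2)$ as $-\partial_{z_1}\xi(z_1-z_2)$ or as $\partial_{z_2}\xi(z_1-z_2)$, and integrate by parts. With a subscript $i$ denoting evaluation at $z_i$, this gives
$$C_{k+1,l}+C_{k,l+1}=\frac12\Res_{z_1=0}\Res_{z_2=0}\varphi_k(z_1)\varphi_l(z_2)\,(\wp_1'-\wp_2')\,\xi(z_1-z_2).$$
We now use the addition formula $\xi(z_1-z_2)=\xi_1-\xi_2+\frac12\frac{\wp_1'+\wp_2'}{\wp_1-\wp_2}$ and the equation $\wp'^2=4\wp^3-20G_4\wp-\frac73G_6$. They give
$$(\wp_1'-\wp_2')\,\xi(z_1-z_2)=(\wp_1'-\wp_2')(\xi_1-\xi_2)+2(X_1P_1+X_2P_2+P_1P_2)-12DG_2 .$$
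The variables are now separated. By \eqref{phi},
$$\Res\varphi_k\wp'=0,\qquad \Res\varphi_k\wp'\xi=2B_k,\qquad \Res\varphi_kXP=(2k+3)B_k,\qquad \Res\varphi_kP=-B_{k-1}.$$
Therefore
$$C_{k+1,l}+C_{k,l+1}=B_{k-1}B_{l-1}+(2l+4)A_kB_l+(2k+4)A_lB_k-6(DG_2)A_kA_l .$$
In view of \eqref{E2}, this is
\begin{equation}\label{E3}
C_{k+1,l}+C_{k,l+1}=B_{k-1}B_{l-1}+(2l+4)A_kB_l-A_l\,DA_{k+1}.
\end{equation}

The identities \eqref{E0}--\eqref{E3} determine the three families among quasimodular forms of the stated weights. Indeed, applying $\sT$ to \eqref{E2} and using \eqref{E1} gives
$$(8k+12)A_{k+1}=2DA_k+(4k+8)B_{k-1}+24G_2A_k-12(DG_2)A_{k-1}.$$
This determines $A_{k+1}$ from earlier terms, and \eqref{E2} then determines $B_k$. Finally \eqref{E0} and \eqref{E3} determine $C_{kl}$ by induction on $l$. The first values are
\begin{gather*}
A_1=2G_2,\qquad A_2=2G_2^2+\tfrac16G_4,\qquad B_0=DG_2,\\
B_1=-\tfrac83G_2^3+\tfrac43G_2G_4-\tfrac7{360}G_6,\qquad C_{11}=-\tfrac{16}3G_2^3+\tfrac{10}3G_2G_4-\tfrac7{72}G_6 .
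\end{gather*}

\section{Stationary potential of $S$}

In this section we evaluate $\cA_k$, $\cB_k$ and $\cC_{kl}$ at $s=0$, by checking that they satisfy \eqref{E0}--\eqref{E3}. They have the required weights, by Theorem \ref{anomaly}.

The divisor equations \eqref{divisor} give \eqref{E0}. The string equation \eqref{string} gives $\partial_0\cA_k=\cA_{k-1}$ and $\partial_0\cB_k=\cB_{k-1}$ at $s=0$, so \eqref{order0} becomes \eqref{E1}.

Next we compute $\partial_{k+1}\cB_l$ in two ways, from \eqref{mixed} and from Theorem \ref{transport}. At $s=0$ the result is
$$\cC_{k+1,l}+\cA_l\,D\cA_{k+1}=(2l+4)\cA_k\cB_l+\cB_{k-1}\cB_{l-1}-\cC_{k,l+1},$$
which is \eqref{E3}.

It remains to check \eqref{E2}. The form $\cA_1$ has weight $2$ and satisfies $\sT\cA_1=2$, so $\cA_1=2G_2$. Equation \eqref{E3} for $k=l=0$ reads $2\cB_0=4\cB_0-D\cA_1$, so $\cB_0=DG_2$. Since $\cC$ is symmetric, the equations \eqref{E3} for the pairs $(k,0)$ and $(0,k)$ have the same left-hand side. Equating their right-hand sides gives
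$$4\cA_k\cB_0-D\cA_{k+1}=(2k+4)\cB_k-\cA_k\,D\cA_1,$$
which is \eqref{E2}.

Thus $\cA_k$, $\cB_k$, $\cC_{kl}$ restrict to $A_k$, $B_k$, $C_{kl}$ at $s=0$. There we also have $\cM=1/\Delta$ and $\Phi=0$. Theorem \ref{structure} now gives Oberdieck's conjecture.

\begin{thm}\label{stationary}
For every K3 surface and every primitive effective class $\beta$,
$$Z_\beta\big|_{s=0}=[q^{\beta^2/2}]\ \frac1{\Delta}\exp\Big(\sum_kA_k\,\gamma_k\cdot\beta+\frac12\sum_{k,l}C_{kl}\,\gamma_k\cdot\gamma_l+\sum_kB_k\,p_k\Big),$$
where $A_k$, $B_k$ and $C_{kl}$ are the residues \eqref{ABC}.
\end{thm}

\section{Descendant potential of $S$}

We now restore the variables $s$. Introduce the following polynomials in two variables, which reduce to $A_k$ and $C_{kl}$ at $(u,v)=(0,1)$:
\begin{equation}\label{uv}
\begin{aligned}
A_k(u,v)&=\sum_{i=0}^k\frac{u^i}{i!}\,v^{2(k-i)+1}A_{k-i},\\
C_{kl}(u,v)&=\frac{u^{k+l+1}}{k!\,l!\,(k+l+1)}+\sum_{i=0}^k\sum_{j=0}^l\frac{u^{i+j}}{i!\,j!}\,v^{2(k+l-i-j)+2}C_{k-i,l-j}.
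\end{aligned}
\end{equation}
They satisfy
$$\partial_uA_k(u,v)=A_{k-1}(u,v),\qquad \partial_uC_{kl}(u,v)=C_{k-1,l}(u,v)+C_{k,l-1}(u,v)+\delta_{k0}\delta_{l0}.$$

Substitute $u=\cC_{00}$ and $v=\cA_0$. By \eqref{string} and Theorem \ref{transport},
$$Lu=1,\qquad Lv=0,\qquad V_ku=0,\qquad V_kv=\cA_kv .$$
Hence $A_k(u,v)$ and $C_{kl}(u,v)$ satisfy the string equations \eqref{string}. If $h$ is a quasimodular form of weight $r$, then
$$V_k(u^iv^jh)=(j-r)\,\cA_k\,u^iv^jh .$$
We have $j-r=1$ in every term of $A_l(u,v)$, and $j=r$ in every term of $C_{lm}(u,v)$. So these series also satisfy the equations of Theorem \ref{transport} for $\cA_l$ and $\cC_{lm}$.

Consider the differences $\cA_l-A_l(u,v)$ and $\cC_{lm}-C_{lm}(u,v)$. They vanish at $s=0$ and satisfy homogeneous linear equations. Suppose they are all $O(s^n)$. The equations involving $L$ show that their derivatives $\partial_0$ are $O(s^n)$. The equations involving $V_k$ then show the same for their derivatives $\partial_{k+1}$. So the differences are $O(s^{n+1})$, and by induction they vanish:
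$$\cA_k=A_k(u,v),\qquad \cC_{kl}=C_{kl}(u,v).$$
The divisor equations \eqref{divisor} now express $\cB_k$ through $u$ and $v$. They also give the hodograph equations
\begin{equation}\label{hodograph}
u-\sum_ks_{k+1}C_{k0}(u,v)=s_0,\qquad v-\sum_ks_{k+1}A_k(u,v)=1,
\end{equation}
which have a unique formal solution with $(u,v)=(0,1)$ at $s=0$.

It remains to find $\cM$. Let $J$ be the Jacobian determinant of the left-hand sides of \eqref{hodograph} with respect to $(u,v)$. Temporarily replace the $1$ in \eqref{hodograph} by a variable $x$, so that $1/J=\partial(u,v)/\partial(s_0,x)$. Implicit differentiation shows that $u$ and $v$ are both killed by $\partial_{k+1}-\cA_k\partial_x-\cC_{k0}\partial_0$. Liouville's formula for the Jacobian then gives
$$(\partial_{k+1}-\cA_k\partial_x-\cC_{k0}\partial_0)\log(1/J)=\partial_x\cA_k+\partial_0\cC_{k0}.$$

The equations \eqref{hodograph} are homogeneous if $G_j$ has degree $j$, the variables $x,v$ have degree $-1$, and $u,s_k$ have degree $0$. Hence $\wt-x\partial_x$ kills $J$ and multiplies $\cA_k$ by $-1$. At $x=1$ the last formula becomes
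$$V_k\log(1/J)=(\wt+1)\cA_k+\partial_0\cC_{k0}.$$
We also have $V_k\log(1/\Delta)=12\cA_k$ and $V_k\log v^{-3}=-3\cA_k$. Adding the three, we see that $1/(\Delta v^3J)$ satisfies the equation of Theorem \ref{transport} for $\cM$.

By homogeneity, $Lu=1$ and $Lv=0$ hold for all $x$. Since $L$ commutes with $\partial_0$ and $\partial_x$, it follows that $LJ=0$. Thus $\log(\cM\Delta v^3J)$ is killed by $L$ and by all the $V_k$, and it vanishes at $s=0$. The induction used above shows that it is zero. With Theorem \ref{structure} we get

\begin{thm}\label{main}
Let $S$ be a K3 surface and $\beta$ a primitive effective class. Let $(u,v)$ be the formal solution of \eqref{hodograph}, and let $J$ be the Jacobian determinant of that system. Then the reduced descendant potential of $\beta$, in all genera and with arbitrary insertions, is
\begin{multline*}
Z_\beta=\mathrm e^{-\Phi}\,[q^{\beta^2/2}]\ \frac1{\Delta\,v^3J}\,\exp\Bigg(\sum_kA_k(u,v)\,\gamma_k\cdot\beta+\frac12\sum_{k,l}C_{kl}(u,v)\,\gamma_k\cdot\gamma_l\\
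+\sum_kp_k\Big(C_{0,k+1}(u,v)-\sum_ls_{l+1}C_{l,k+1}(u,v)\Big)\Bigg),
\end{multline*}
where $A_k(u,v)$ and $C_{kl}(u,v)$ are given by \eqref{ABC} and \eqref{uv}.
\end{thm}

For instance, for every primitive class and every $k\ge0$,
$$\langle\tau_{k+1}(1)\rangle_\beta=[q^{\beta^2/2}]\ \frac{(2k-2)A_k+B_{k-2}}{\Delta}.$$
For classes of small square the formula becomes elementary. Put $a_k=\frac{(-1)^k}{4^k(2k+1)!!}$.

\medskip\noindent\textsc{Square} $-2$. Only the values at $q=0$ enter. There $X=\frac14\coth^2\frac z2$, so $A_k=a_k$, and \eqref{E2}, \eqref{E3} give $B_k=C_{kl}=0$. For $s_0=0$ we have $u=0$ and $\mathrm e^{-\Phi}=1-s_1$, and \eqref{hodograph} reduces to $v=1+\sum_ks_{k+1}a_kv^{2k+1}$. With $g=\sum k_i+\sum l_j$, Lagrange inversion yields
$$\Big\langle\prod_{i=1}^r\tau_{k_i+1}(1)\prod_{j=1}^n\tau_{l_j}(\gamma_j)\Big\rangle_\beta=\prod_{i=1}^r(2g-3+n+i)\,a_{k_i}\ \prod_{j=1}^na_{l_j}(\gamma_j\cdot\beta).$$
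This agrees with Maulik's formula \cite{M} for the resolution of the $A_1$ singularity, which was not used above.

\medskip\noindent\textsc{Square} $0$. To first order in $q$ we have $B_k=a_kq$ and, for $k\ge1$, $A_k=a_k\big(1+8(2k+1)(k-2)q\big)$. Hence, for $k\ge1$,
$$\langle\tau_k(\pt)\rangle_\beta=a_k,\qquad \langle\tau_k(\gamma)\rangle_\beta=8(k-1)(2k-1)\,a_k\,(\gamma\cdot\beta).$$

\begin{rem}
The following interpretation is not needed for the proofs. The function $U(x)=u+v^2P(vx)$ is the cnoidal wave with mean $u$ and wave number $v$. Under the KdV flow $U_t=UU_x-\frac1{12}U_{xxx}$ it evolves by $U_t=v^{-1}A_1(u,v)\,U_x$. More generally, $A_k$ and $C_{kl}$ are the expansion coefficients at infinity of the holomorphic differential and of the Bergman kernel of its spectral curve. These are the frequencies and the quadratic form of the one-gap tau function (compare \cite{IM}). Where target curves lead to the quantized dispersionless KdV hierarchy, the K3 surface leads to the periodic wave of the classical dispersive one.
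\end{rem}

\end{document}
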